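\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\Span}{\operatorname{span}}

\begin{document}
\title[Geodesics in dimension four]{Subriemannian geodesics in dimension four are differentiable but need not be $C^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in a smooth subriemannian manifold of corank at most two, and hence in every one of dimension at most four, each geodesic is differentiable at every time. The step is arbitrary and no equiregularity is assumed. This regularity is optimal: we construct a smooth structure on $\R^4$ with a geodesic whose velocity is discontinuous. As a consequence, we determine all the ranks and dimensions in which geodesics are necessarily of class $C^1$.
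\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Since Montgomery's discovery of strictly abnormal minimizers \cite{Montgomery}, a central question of subriemannian geometry has been how regular a geodesic must be, see \cite{Agrachev}. At first order the question has two parts: whether the velocity exists at every time, and whether it is continuous.

Hakavuori and Le Donne \cite{HL} proved that geodesics have no corners. This settles the first part at those times where one-sided derivatives are known to exist. Without that knowledge, one can say that some blow-up is a line \cite{MPV}, and that so is every sufficiently iterated blow-up \cite{HL2}. Continuity of the velocity is known in rank two and step at most four \cite{BCJPS}, and more generally in step at most five \cite{LL}. In arbitrary step, it was proved for analytic structures in dimension three by Belotto da Silva, Figalli, Parusi\'nski, and Rifford \cite{BFPR}.

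In the opposite direction, the first non-smooth geodesic was found in \cite{CJMRSSS}, and less regular ones, still of class $C^1$, in \cite{RSS,CLN1,CLN2}. A geodesic with discontinuous velocity was then obtained by Wang and Zelenko \cite{WZ}, see the account in \cite{LL}. Le Donne and Lokutsievskiy \cite[Section 1.3]{LL} announce one for a structure of rank five on $\R^8$, as well as a non-differentiable geodesic in very large rank.

Here we answer both parts of the question in corank two, with no assumption on the step. The two answers are different.

\begin{theorem}\label{thm:diff}
In a subriemannian manifold of corank at most $2$, every geodesic is differentiable at every time. In particular, this holds in all subriemannian manifolds of dimension at most $4$.
\end{theorem}

\begin{theorem}\label{thm:example}
There is a smooth subriemannian structure of rank $2$ on $\R^4$ with a geodesic that is not of class $C^1$. One can arrange that the geodesic is $C^\infty$ outside a single interior time, or that its velocity is discontinuous on a set of positive measure.
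\end{theorem}

A short argument excludes such examples in corank one. Thus four is the least dimension in which $C^1$ regularity fails, and we obtain a complete classification.

\begin{corollary}\label{cor:class}
Let $2\le r\le n$. All geodesics of all subriemannian manifolds of rank $r$ and dimension $n$ are of class $C^1$ if and only if $n-r\le1$.
\end{corollary}

The structure in Theorem~\ref{thm:example} is not analytic. We do not decide whether there is an analytic example in dimension four, nor whether Theorem~\ref{thm:diff} extends to corank three.

\subsection{The idea of the argument}
Theorem~\ref{thm:diff} relies on the method of cutting a curve and correcting its endpoint, which comes from \cite{LM,HL}. In \cite{HL2} this method was used to show that the last layer of a Carnot group can be discarded when blowing up a geodesic. We prove a version of this principle on manifolds, with an error of power type. In corank two, what remains is an almost minimizing curve issuing from the origin of a homogeneous structure of corank at most one.

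Such a structure may have infinite geodesics that are not lines, so one cannot simply discard another layer. Instead, we show that in each range of scales $[R^{1+\delta/2},R]$ the curve is almost straight, except possibly around one scale. To cross that scale, we use translation symmetries to move a short straight piece from the far part of the curve to its beginning. If the directions on the two sides of the exceptional scale were different, this would create a corner, which we could cut. The resulting estimates are summable, see Lemma~\ref{lem:direction}.

For Theorem~\ref{thm:example} we start from the Martinet structure $dz=y^2dx$. There a small loop, the Euler soliton, is the cheapest way to decrease $z$. We put infinitely many loops along the $x$-axis. A competitor could save length of order $\eps$ by skipping a loop of size $\eps$, but it would have to carry an error $\eps^3$ in $z$ to some larger loop. A fourth coordinate, with $dw=F\,dx$ and $F\ge0$, records the square of this error between the loops. The record is $\eps^6$ times a weight, which we take much larger than $\eps$. On the other hand, $F$ vanishes along the whole curve to order six in the subriemannian sense, so the saved length can erase only about $\eps^7$. Finally, the soliton satisfies a polynomial equation. This lets us make the structure bracket generating even at the points where the loops accumulate.

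The use of a coordinate that integrates a non-negative function goes back to \cite{Montgomery,LS} and underlies \cite{CJMRSSS,CLN1,CLN2}. As in \cite{CLN2}, we bound the maximum of that function along a competitor by a power of its integral.

\subsection{Definitions}
A \emph{subriemannian manifold} is a smooth $n$-manifold $M$ with a smooth bracket-generating subbundle $\Delta\subset TM$ carrying a smooth inner product. Its \emph{rank} $r$ is the rank of $\Delta$, its \emph{corank} is $n-r$, and its distance is denoted by $d$. A \emph{geodesic} is a length-minimizing horizontal curve parametrized by arc length.

Given a local frame $X_1,\dots,X_r$ of $\Delta$, we put $X_v=\sum v_iX_i$. The \emph{control} of a horizontal curve $\gamma$ is the function $u$ with $\dot\gamma=X_u(\gamma)$. For a word $J=(i_1,\dots,i_j)$ of length $|J|=j$ we put $X_J=[X_{i_1},[\dots,X_{i_j}]]$. The vectors $X_J(p)$ with $|J|\le j$ span a space $\Delta^j(p)$, and the \emph{step} at $p$ is the least $s$ with $\Delta^s(p)=T_pM$. The step is upper semicontinuous.

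We use the following standard facts, written in coordinates. See \cite{Bellaiche,Jean} for (F1), (F2), (F4), \cite{Strichartz} for (F3), and \cite{ABB} for (F5).
\begin{itemize}
\item[(F1)] On compact subsets of a region where the step is at most $s$, nearby points satisfy $d(q,q')\le C|q-q'|^{1/s}$. This is uniform under $C^\infty$-small perturbations of the frame.
\item[(F2)] For small $\tau\in\R$, some control of $L^1$ norm $O(|\tau|^{1/|J|})$ has flow $q\mapsto q+\tau X_J(q)+O(|\tau|^{1+1/|J|})$, locally uniformly in $q$.
\item[(F3)] The flow of a control $v$ is $q\mapsto\exp(Z_1+\dots+Z_s)(q)+O(\|v\|_{L^1}^{s+1})$. Here $Z_1=X_{\int v}$, and $Z_j$ is a universal linear combination of integrals over simplices of $[X_{v(t_1)},[\dots,X_{v(t_j)}]]$.
\item[(F4)] At a point $p$ of step $s$ there are \emph{privileged coordinates}, with weights in $\{1,\dots,s\}$ and associated dilations $\delta_\rho$. They are centered at $p$, we have $X_i(p)=\partial_i$, and the coordinate vectors of weight at most $j$ span $\Delta^j(p)$. The fields $\rho(\delta_{1/\rho})_*X_i$ extend smoothly to $\rho=0$. Their limits $\hat X_i$ are polynomial, homogeneous of degree $-1$, and of step at most $s$ everywhere. Moreover $\hat X_J(0)=X_J(p)$ modulo $\Delta^{|J|-1}(p)$.
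\item[(F5)] A geodesic is either \emph{normal}, in which case it is the projection of a solution of the Hamiltonian equations and is smooth, or \emph{abnormal}. In the latter case there is a nowhere zero covector $\lambda$ along it that annihilates $\Delta$ and satisfies $\frac d{dt}\lambda(Z)=\lambda([X_u,Z])$ for all vector fields $Z$.
\end{itemize}
The letter $C$ denotes a constant that may change from line to line.

\section{Preliminary lemmas}
\subsection{Almost minimizers in corank one}
Let $K$ be a Euclidean space and let $A$ be a $1$-form on $K$ whose coefficients are homogeneous polynomials of degree $m\ge1$. The \emph{flux} of a curve in $K$ is the integral of $A$ along it. Put $B=dA$ and
\[
W=\ker B\quad\text{if }m=1,\qquad W=\{v\in K:\partial_vB=0\}\quad\text{if }m\ge2.
\]
Write points of $K=W\oplus W^\perp$ as $(x,y)$. We only compare fluxes of curves with common endpoints, so we may add an exact form to $A$. Hence we may assume that
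\begin{equation}\label{eq:normalform}
A=\sum_i a_i(y)\,dx_i+A',
\end{equation}
where $A'$ involves only $y$ and $dy$, and all coefficients are still homogeneous of degree $m$. For $m=1$ this is clear, with $a_i=0$. For $m\ge2$, the coefficients of $B$ depend only on $y$. Since $dB=0$, those of $dx_i\wedge dx_j$ are constant, hence zero. Thus $B=\sum\beta_i\wedge dx_i+B'$ with $\beta_i$ and $B'$ closed forms on $W^\perp$, and we take their primitives.

The first lemma gives the cost of correcting an error in the flux. Corrections are cheaper away from $W$.

\begin{lemma}\label{lem:correct}
Assume $B\ne0$. Let $\sigma$ be a Lipschitz curve in $K$ starting at $0$, and let $\zeta\in\R$. One can change the flux of $\sigma$ by $\zeta$, keeping its endpoints, while adding length at most $C|\zeta|^{1/(m+1)}$. If $\sigma$ passes through a point $q$ with $|y(q)|\ge Y>0$, one can do so while adding length at most $C(|\zeta|/Y)^{1/m}$.
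\end{lemma}
\begin{proof}
For the first claim, insert a dilated, and possibly reversed, copy of a fixed loop at $0$ of non-zero flux.

For the second, suppose first that $m=1$. Translate the arc from $0$ to $q$ by a vector $h$, and reconnect it with two segments. The flux changes by $\pm B(h,q)$, which equals $\zeta$ for some $h$ with $|h|\le C|\zeta|/Y$.

Let now $m\ge2$. On the space of closed polynomial $2$-forms of degree at most $m-1$, the supremum of the integral of a primitive over the loops at $0$ of length at most $1$ is a norm. It is therefore comparable to the largest coefficient. Consider the pull-back of $B$ under $h\mapsto q+\eta h$. Its homogeneous part of degree $m-2$ is $\eta^m\partial_qB$, whose norm is at least $\eta^mY/C$ by the definition of $W$. So some loop at $q$ of length at most $\eta$ has flux at least $\eta^mY/C$. Shrinking and reversing this loop gives all fluxes of smaller absolute value.
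\end{proof}

Fix $\delta\in(0,1]$. We call a $1$-Lipschitz curve $c=(x,y)\colon[0,T]\to K$ with $c(0)=0$ an \emph{almost minimizer} if, for all small $R$, every Lipschitz curve with the same endpoints and flux as $c|_{[0,R]}$ has length at least $R-CR^{1+\delta}$. For such a curve put
\[
\theta(t)=c(t)/t,\qquad e(t)=1-|\theta(t)|.
\]
If $v$ is a unit vector with $v\cdot c(R)=|c(R)|$, then $\int_0^R|\dot c-v|^2\le2Re(R)$. By Jensen's inequality,
\begin{equation}\label{eq:basic}
|\theta(t)-\theta(R)|^2\le8\,e(R)\,R/t\qquad\text{for }0<t\le R.
\end{equation}

The next lemma is the main step toward Theorem~\ref{thm:diff}. Its first part isolates one exceptional scale $Y$. Its second part compares the directions of the curve below and above that scale.

\begin{lemma}\label{lem:scales}
Let $c$ be an almost minimizer, let $R$ be small, and put $Y=\max_{[0,R]}|y|$. For $R^{1+\delta/2}\le t\le R$,
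\begin{equation}\label{eq:excess}
e(t)\le C\min(t/Y,\,Y/t)^{1/(m+1)}+CR^{\delta/2},
\end{equation}
where the minimum is $0$ if $Y=0$. If $0<t\le Y\le R/2$ and $\omega=\sqrt{e(R)}+Y/R$, then
\begin{equation}\label{eq:bridge}
|\theta(t)-\theta(R)|^2\le C\Big(\frac tY\Big)^{1/m}+C\,\frac Yt\,\omega^{1/m}+C\,\frac{R^{1+\delta}}t.
\end{equation}
\end{lemma}
\begin{proof}
Replacing $c|_{[0,t]}$ by its chord gives a curve of length $t-te(t)$. If $t\ge Y$, the flux changes by $O(tY^m)$. The first claim of Lemma~\ref{lem:correct} and almost minimality at time $t$ give $te(t)\le C(tY^m)^{1/(m+1)}+Ct^{1+\delta}$. (If $B=0$, then $Y=0$ and no correction is needed.) If $t\le Y$, the flux changes by $O(t^{m+1})$, and $c|_{[t,R]}$ contains a point with $|y|=Y$. The second claim and almost minimality at time $R$ give $te(t)\le Ct(t/Y)^{1/m}+CR^{1+\delta}$. This proves \eqref{eq:excess}.

For \eqref{eq:bridge}, put $h=t/R\le\omega$ and $v=x(R)/R\in W$. The linear map
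\[
L(x,y)=\big((1-h)x,\,(1-h)^{-1/m}y\big)
\]
preserves the sum in \eqref{eq:normalform} and multiplies $A'$ by $1+O(h)$. We have
\begin{gather*}
|L\dot c|\le1-h+Ch|\dot y|,\\
\int_0^R|\dot y|\le|y(R)|+\int_0^R|\dot c-\theta(R)|\le CR\omega.
\end{gather*}
Follow the segment from $0$ to $tv$, then the curve $tv+Lc|_{[0,R]}$, and then the segment to $c(R)$. The last segment has length $O(hY)$, because $tv=hx(R)$. Since $A$ vanishes on $W$ and is invariant under translations in $W$, the flux of this curve differs from that of $c|_{[0,R]}$ by $O(t\omega Y^m)$.

Now cut the corner at $tv$, replacing the arc from $0$ to $tv+Lc(t)$ by its chord. The new curve has length at most
\[
t\,|v+\theta(t)|+R-2t+Ct\omega,
\]
and its error in flux is $O(t^{m+1}+\omega Y^{m+1})$. It still contains a point with $|y|\ge Y$. Correcting the flux by Lemma~\ref{lem:correct} and using almost minimality, we get
\[
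t\big(2-|v+\theta(t)|\big)\le Ct(t/Y)^{1/m}+CY\omega^{1/m}+CR^{1+\delta}.
\]
Since $|v|,|\theta(t)|\le1$, the parallelogram law gives $|v-\theta(t)|^2\le4(2-|v+\theta(t)|)$. As $|v-\theta(R)|\le\omega$, we obtain \eqref{eq:bridge}.
\end{proof}

We now chain these estimates along a rapidly decreasing sequence of scales.

\begin{lemma}\label{lem:direction}
If $c$ is an almost minimizer, then $\theta(t)$ converges to a unit vector as $t\to0$.
\end{lemma}
\begin{proof}
Put $\kappa=\delta/(10m+10)$, and call $R$ \emph{good} if $e(R)\le R^\kappa$. For small $R$, with $Y$ as above, define
\[
R'=R^{1+\delta/8}\quad\text{if }Y\le R^{1+\delta/4},\qquad R'=R^{1+\delta/2}\quad\text{otherwise}.
\]
By \eqref{eq:excess}, $R'$ is good. We claim that for some $\beta>0$, as $R\to0$ through good values,
\begin{equation}\label{eq:claim}
|\theta(R')-\theta(R)|=O(R^\beta),\qquad \max_{t\in[R',R]}|\theta(t)-\theta(R)|\to0.
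\end{equation}
This suffices. Indeed, start from a small good $R_0$ and put $R_{k+1}=R_k'$. Then $\sum R_k^\beta<\infty$, so $\theta(R_k)$ converges, and the limit is a unit vector because the $R_k$ are good. The second part of \eqref{eq:claim} takes care of the intermediate times.

Let $t,t'\in[R^{1+\delta/2},R]$ lie on the same side of $Y$. Summing \eqref{eq:basic} over dyadic scales and using \eqref{eq:excess}, we get
\begin{equation}\label{eq:dyadic}
|\theta(t)-\theta(t')|\le C\max_{\tau\in\{t,t'\}}\min(\tau/Y,\,Y/\tau)^{1/(2m+2)}+CR^{\delta/5}.
\end{equation}
This proves \eqref{eq:claim} when $Y\le R^{1+\delta/4}$. Otherwise put $b=\kappa/(4m)$ and $\eta=YR^b\ge R'$. By \eqref{eq:dyadic}, the oscillation of $\theta$ on $[R',\eta]$ is bounded by a positive power of $R$. If $Y\ge R^{1+\kappa/2}$, then $\eta\ge R^{1+3\kappa/4}$. Since $R$ is good, \eqref{eq:basic} gives a bound of the same kind on $[\eta,R]$, and \eqref{eq:claim} follows again.

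There remains the case $R^{1+\delta/4}<Y<R^{1+\kappa/2}$. Here $\omega\le2R^{\kappa/2}$, so \eqref{eq:bridge} gives
\begin{equation}\label{eq:below}
|\theta(t)-\theta(R)|^2\le C(t/Y)^{1/m}+CR^b\qquad\text{for }\eta\le t\le Y.
\end{equation}
Taking $t=\eta$ proves the first part of \eqref{eq:claim}. Suppose that the second part fails along a sequence $R_k\to0$, with corresponding values $Y_k$, at times $t_k$. By \eqref{eq:dyadic} and \eqref{eq:below}, the ratios $t_k/Y_k$ stay away from $0$ and $\infty$. Passing to a subsequence, we may assume that $t_k/Y_k\to t_*>0$, that $\theta(R_k)$ converges to a unit vector $v\in W$, and that the curves $c(Y_k\,\cdot)/Y_k$ converge locally uniformly to a curve $\sigma$ with $\sigma(t_*)\ne t_*v$. By \eqref{eq:below}, the right derivative of $\sigma$ at $0$ is $v$.

Since $Y_k>0$, we have $B\ne0$. Thus $dz=A$ defines a subriemannian structure on $K\times\R$. Its distance is continuous and the fluxes converge, so the lift of $\sigma|_{[0,t_*]}$ is a geodesic.

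If this geodesic is normal, then $\ddot\sigma=\lambda B_\sigma(\dot\sigma,\cdot)$ for a constant $\lambda$. The line $t\mapsto tv$ solves the same equation with the same initial data, so $\sigma(t)=tv$.

If it is abnormal, then $B_\sigma(\dot\sigma,\cdot)=0$. Evaluating on $\partial_{x_i}$, we see that each $a_i$ is constant along $\sigma$, hence zero. So we can reparametrize the $y$-component of $\sigma$ and modify its $x$-component freely without changing the flux. Let $\ell(t)$ be the length of the $y$-component on $[0,t]$. By minimality, the unit-speed curve $(x(\sigma(t)),\ell(t))$ is a straight segment. The initial velocity of its first component is the unit vector $v$, so $\ell=0$ and again $\sigma(t)=tv$. Both cases contradict $\sigma(t_*)\ne t_*v$.
\end{proof}

\subsection{Minimizing loops}
For $0<\eps\le1$, the \emph{Euler soliton} $\Gamma_\eps$ is the unit-speed planar curve
\[
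x=t-\eps\tanh(2t/\eps),\qquad y=\eps\sech(2t/\eps),\qquad t\in\R.
\]
It satisfies $\dot x=1-2y^2/\eps^2$, $\ddot y=4y\dot x/\eps^2$, and $\int(1-\dot x)\,dt=2\eps$. Put
\begin{gather*}
T_H(y)=\tfrac16(H^2+2y^2)\sqrt{H^2-y^2},\\
P_H(y,z)=36z^2+4y^6-3H^4y^2-H^6,
\end{gather*}
so that $P_H=36(z^2-T_H^2)$ for $|y|\le H$. The lift of $\Gamma_\eps$ defined by $dz=y^2dx$ and $z(0)=0$ has $z=T_\eps(y)$ for $t\le0$ and $z=-T_\eps(y)$ for $t\ge0$. In particular $P_\eps=0$ on the lift, and $\int_{\Gamma_\eps}y^2dx=-\eps^3/3$.

The soliton is known to lift to an infinite geodesic of the Engel group \cite{AS}, see also \cite{BM} for the use of calibrations in this context. We need a quantitative form of its minimality.

\begin{lemma}\label{lem:soliton}
Let $\sigma=(x,y)\colon\R\to\R^2$ be a unit-speed curve obtained from $\Gamma_\eps$ by replacing a compact arc with a curve of length at most $10$. Define $z$, $\eps'\in\R$, and $D_0$ by
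\begin{gather*}
z(t)=\frac{\eps^3}6+\int_{-\infty}^ty^2dx,\qquad \int_\sigma y^2dx=-\frac{\eps'^3}3,\\
D_0=\int(1-\dot x)\,dt-2\eps'.
\end{gather*}
Then $D_0\ge0$, and $|P_\eps(y,z)|\le C(D_0^{1/4}+|\eps'-\eps|)$ along $\sigma$, with $C$ absolute.
\end{lemma}
\begin{proof}
The quantities $H=\max|y|$, $\sup|z|$, and $\int y^2dt$ are bounded by an absolute constant. Fix a time at which $|y|=H$. Below, the upper signs are used before this time and the lower signs after it. Put $q=\sqrt{H^2-y^2}$ and consider the unit vector
\[
V=\big(1-2y^2/H^2,\ \pm2yq/H^2\big).
\]
Let $E=\frac12\int|\dot\sigma-V|^2=\int(1-V\cdot\dot\sigma)$. Since $\int_0^H2yq\,dy=2H^3/3$, we have
\begin{equation}\label{eq:calibration}
\int(1-\dot x)\,dt=E+\frac{2\eps'^3}{3H^2}+\frac{4H}3.
\end{equation}
Equivalently,
\begin{equation}\label{eq:defect}
D_0=E+\frac{2(H-\eps')^2(2H+\eps')}{3H^2}.
\end{equation}
So $D_0\ge0$ if $\eps'\ge0$, while for $\eps'<0$ this is clear from the definition.

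It suffices to show that $P_\eps=O(\beta)$ whenever $D_0^{1/4}+|\eps'-\eps|<\beta\le1$. If $\eps'<0$, then $\eps,|\eps'|\le\beta$, and \eqref{eq:calibration} gives $H\le2\beta$. If $\eps'\ge0$, then \eqref{eq:defect} gives $|H-\eps|\le C\beta$ and $E\le\beta^4$. Therefore, if $H\le2\beta$, then $\eps$, $y$, and $z$ are all $O(\beta)$ and we are done.

Assume $H>2\beta$. Let $T$ be the continuous function of $y$ that equals $T_H$ where $q\ge\beta$ and is constant where $q\le\beta$. Then $T=T_H+O(\beta)$. Put $\Theta=z\mp T(y)$. Since $T_H'=y(H^2-2y^2)/(2q)$, the vector $(y^2,\mp T_H')$ is orthogonal to $V$. Where $q\le\beta$, the first component of $V$ is negative. Hence, almost everywhere,
\[
\dot\Theta\le C\beta^{-1}|y|\,|\dot\sigma-V|.
\]
The jump of $\Theta$ at the change of sign is $O(\beta)$. By the Cauchy--Schwarz inequality, $\Theta$ increases by at most $C\sqrt E/\beta+C\beta\le C\beta$ over any interval. Its limits at $-\infty$ and $+\infty$ are $(\eps^3-H^3)/6$ and $(\eps^3-2\eps'^3+H^3)/6$, both $O(\beta)$. So $\Theta=O(\beta)$ everywhere. It follows that $P_H=O(\beta)$, and then $P_\eps=O(\beta)$.
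\end{proof}

The soliton reaches the $x$-axis only asymptotically. The next lemma truncates its tails and adjusts the structure, so that no minimality is lost. From now on $ds$ is the Euclidean length element of the $(x,y)$-plane. Thus $ds-dx$ is a non-negative measure along each oriented curve.

\begin{lemma}\label{lem:block}
Let $0<\rho<1$, and let $\nu\colon\R\to[0,1]$ be smooth, supported in $\{\rho<|x|<7\rho\}$, and positive on $\{2\rho\le|x|\le6\rho\}$. For all small $\eps$ there are smooth functions $N(x,y)$, $G(x,y)$, $P(x,y,z)$ and a smooth regular curve $\gamma$ in $\R^3$ satisfying $dz=G\,dx$, with the following properties. We write $L=\int N\,ds$.
\begin{enumerate}
\item[(a)] The functions $N-1-\nu(1+y^2)$, $G-y^2$, and $P-P_0$ are polynomials in $(y,z)$ of degrees at most $1$, $1$, and $5$. Their coefficients are functions of $x$ that are supported in $\{|x|\le6\rho\}$ and tend to $0$ in $C^\infty$ as $\eps\to0$. Moreover $N\ge1+\nu$, and $G=y^2$ for $|x|\ge3\rho$.
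\item[(b)] For $|x|\ge3\rho$, the curve $\gamma$ is the positively oriented $x$-axis. At some point with $x=0$, its planar direction is $(-1,0)$. Along $\gamma$ we have $P=0$ and $N=1+\nu$, and $\int_\gamma(1+\nu)(ds-dx)\le3\eps$.
\item[(c)] Let $4\rho\le\xi\le5\rho$ and $0<\mu\le1$. Let $\sigma$ be a Lipschitz curve with $dz=G\,dx$ that goes from $\{x=-\xi\}$ to $\{x=\xi\}$ within $\{|x|\le\xi\}$. Assume that $L(\sigma)\le3$ and that $y^6+z^2\le\mu^6$ at both endpoints. Then $D=L(\sigma)-L(\gamma\cap\{|x|\le\xi\})$ satisfies
\[
D+C\mu\ge\frac14\int_{\sigma\cap\{|x|\ge3\rho\}}\nu\,(ds-dx).
\]
If moreover $D\le\mu$, then $|P|\le C\mu^{1/4}$ along $\sigma$.
\end{enumerate}
The constant $C$ is absolute.
\end{lemma}
\begin{proof}
For small $\eps$, the part of the lifted soliton in $\{|x|\ge\rho\}$ is a graph $y=f(x)$, $z=\zeta(x)$, with $\zeta'=f^2$. There $\zeta=O(\eps^3)$, and $f$ and each of its derivatives are smaller than any power of $\eps$. Fix a smooth cutoff $\psi$ equal to $1$ for $|x|\le2\rho$ and to $0$ for $|x|\ge3\rho$. Let $\vartheta$ and $\tilde\vartheta$ be the angles of inclination of the graphs of $\psi f$ and $f$. Put
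\begin{gather*}
\eta=y-\psi f,\qquad g=(1-\psi)f,\qquad h=(1-\psi)\zeta,\\
j=\sin\tilde\vartheta-(1+\nu)\sin\vartheta.
\end{gather*}
The functions $\nu,g,h,j$ vanish near $|x|=\rho$. We extend them, and all their multiples, by zero to $|x|\le\rho$. Define
\[
N=1+\nu(1+\eta^2),\qquad G=(y+g)^2-\tfrac12\eps^2j'\eta-h'.
\]
Let $P=P_\eps(y+g,z+h)$ for $|x|\le5\rho$ and $P=P_0$ for $|x|\ge6\rho$, interpolating with a fixed cutoff in $x$. Let $\gamma$ be the preimage of the lifted soliton under $(x,y,z)\mapsto(x,y+g,z+h)$.

On $\gamma\cap\{|x|\ge\rho\}$ we have $\eta=0$, so $\gamma$ satisfies $dz=G\,dx$. For $|x|\ge3\rho$ we have $j'=4f/\eps^2$, and hence $G=(y+f)^2-2fy-f^2=y^2$. The other assertions of (a) and (b) follow directly from the definitions.

To prove (c), let $\tilde\sigma=(x,y+g)$ be the sheared planar projection of $\sigma$, with length element $d\tilde s$. For $|x|\ge\rho$, the forms
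\begin{align*}
\tau&=\cos\vartheta\,dx+\sin\vartheta\,dy=\sec\vartheta\,dx+\sin\vartheta\,d\eta,\\
\tilde\tau&=\cos\tilde\vartheta\,dx+\sin\tilde\vartheta\,d(y+g)=\sec\tilde\vartheta\,dx+\sin\tilde\vartheta\,d\eta
\end{align*}
satisfy, for small $\eps$ and $|x|\le5\rho$,
\[
d\tilde s-\tilde\tau\le(1+\nu/2)(ds-\tau).
\]
Indeed, $d\tilde s-\tilde\tau=ds-\tau$ for $|x|\le2\rho$. For $2\rho\le|x|\le5\rho$, regard both as functions on the circle of unit vectors. They vanish with their first derivatives at $(\cos\vartheta,\sin\vartheta)$, and $ds-\tau$ is half the squared distance to this point. Their difference tends to $0$ in $C^2$, uniformly in $x$, while $\nu$ is bounded below.

Consequently, for a function $k(x)$ that vanishes for $|x|\le\rho$,
\[
N\,ds-d\tilde s\ge\tfrac12\nu(ds-\tau)+\nu\eta^2ds+k(x)\,dx-j\,d\eta
\]
in $\{|x|\le5\rho\}$, with equality along $\gamma$. Put
\[
\Pi=\int_\sigma\Big(\tfrac12\nu(ds-\tau)+\nu\eta^2ds\Big)\le3,\qquad\ell=\int_\sigma j'\eta\,dx.
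\]
Attach the two tails of $\Gamma_\eps$ to $\tilde\sigma$ by vertical segments of length at most $\mu$. Let $\hat z$, $\eps'$, and $D_0$ be the quantities of Lemma~\ref{lem:soliton} for the resulting curve. We integrate the last inequality along $\sigma$, subtract the equality along $\gamma$, and integrate $j\,d\eta$ by parts. This gives
\begin{equation}\label{eq:D}
D\ge D_0+2(\eps'-\eps)+\ell+\Pi-4\mu.
\end{equation}

The term $\ell$ is compensated by the choice of $G$. Along $\sigma$,
\begin{equation}\label{eq:zhat}
d\hat z=(y+g)^2dx=d(z+h)+\tfrac12\eps^2j'\eta\,dx,
\end{equation}
so that $\eps'^3=\eps^3-\frac32\eps^2\ell+O(\mu^3)$. For small $\eps$ we have $|j'|\le\eps^2\sqrt\nu$ on $\{|x|\le5\rho\}$. For $|x|\ge2\rho$ this holds because $\nu$ is bounded below. For $|x|\le2\rho$ it follows from $j=-\nu\sin\vartheta$ and the inequality $\nu'^2\le2\|\nu''\|_\infty\nu$, valid for non-negative functions. Hence
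\[
|\ell|\le\int_\sigma|j'\eta|\,ds\le C\eps^2\sqrt\Pi.
\]
Since the cube root is $\frac13$-H\"older, Taylor's formula yields
\[
\eps'=\eps-\ell/2+O(\ell^2/\eps+\mu)=\eps-\ell/2+O(\eps^3\Pi+\mu).
\]
So \eqref{eq:D} implies $D+C\mu\ge D_0+\Pi/2$. This gives the first claim of (c), as $D_0\ge0$ and $\tau=dx$ for $|x|\ge3\rho$.

If $D\le\mu$, then $D_0,\Pi\le C\mu$ and $|\eps'-\eps|\le C\sqrt\mu$. By \eqref{eq:zhat}, also $\hat z=z+h+O(\sqrt\mu)$. The bound on $P$ now follows from Lemma~\ref{lem:soliton}.
\end{proof}

\section{The main results}
\subsection{Reduction to corank one}
In corank at most two, a proper subspace of $T_pM$ has dimension at most $r+1$. Since Riemannian geodesics are smooth, Theorem~\ref{thm:diff} is therefore contained in the following statement, in which the last layer may have any dimension.

\begin{theorem}\label{thm:point}
Let $p$ be a point of step $s\ge2$ in a subriemannian manifold of rank $r$. If $\dim\Delta^{s-1}(p)\le r+1$, then every geodesic $\gamma$ with $\gamma(0)=p$ is differentiable at $0$.
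\end{theorem}
\begin{proof}
Fix an orthonormal frame and privileged coordinates at $p$. They consist of $r$ coordinates $q\in\R^r$ of weight $1$, a group $w$ of coordinates of weight $s$, and at most one coordinate $z$ of intermediate weight $m+1$. Trajectories of the fields $\hat X_i$ satisfy $dz=A$, where $A$ is a $1$-form on $\R^r$ with homogeneous coefficients of degree $m$, and their control is $\dot q$. If $z$ is absent, put $A=0$ and $m=1$.

Restrict $\gamma$ to an interval $[0,T]$ on which it stays in the chart and the step is at most $s$. Let $u$ be its control, and $\phi_t$ the flow of $X_{u(t)}$ from time $0$. Consider the transported brackets, which are also used in \cite{LL}:
\[
S=\Span\big\{(d\phi_t)^{-1}X_J(\gamma(t)):0<t\le T,\ |J|\le s-1\big\}\subset T_pM=\R^n.
\]
By continuity, $S\supset\Delta^{s-1}(p)$. Put
\[
K=\{v\in\R^r:[X_v,X_J](p)\in S\text{ whenever }|J|=s-1\}.
\]
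Differentiating the vectors that define $S$, we get $(d\phi_t)^{-1}[X_{u(t)},X_J](\gamma(t))\in S$ for almost every $t$. So $[X_{u(t)},X_J](p)$ is within $O(t)$ of $S$. By linear algebra, the orthogonal projection $\bar u$ of $u$ to $K$ satisfies $|u(t)-\bar u(t)|\le Ct$.

We claim that $c(t)=\int_0^t\bar u$ is an almost minimizer for the restriction of $A$ to $K$, with $\delta=1/s$. Let $v$ be the derivative of a curve in $K$ of length $\ell\le R$, with the same endpoints and flux as $c|_{[0,R]}$. Denote by $E$ and $\hat E$ the endpoint maps from $0$ for the frames $X_i$ and $\hat X_i$. The error
\[
\zeta=\hat E(v)-\hat E(\bar u|_{[0,R]})
\]
has only $w$-components, and $|\zeta|\le CR^s$.

First we check that $\zeta\in S$. Translations in $w$ preserve the fields $\hat X_i$. Hence the control $v$, followed by the reverse of $\bar u|_{[0,R]}$, steers $0$ to $\zeta$. Its flow is $\exp(Z_1+\dots+Z_s)$, where $Z_j$ lies in the $j$-th layer of the graded nilpotent Lie algebra generated by the $\hat X_a$ with $a\in K$. The vector $Z_j(0)$ has only components of weight $j$. Suppose that $Z_i(0)=0$ for all $i<j$. By homogeneity and induction on the weight, the coordinates of weight less than $j$ then vanish along the trajectory of $\sum Z_i$ from $0$, and those of weight $j$ have constant velocity $Z_j(0)$. Induction on $j$ gives $Z_j(0)=0$ for $j<s$, and $\zeta=Z_s(0)$. This vector lies in $S$ by (F4) and the definition of $K$.

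Next we compare the two frames. By (F4) and Gr\"onwall's inequality,
\begin{align*}
\delta_{1/R}E(v)&=\delta_{1/R}\hat E(v)+O(R),\\
\delta_{1/R}\gamma(R)&=\delta_{1/R}\hat E(\bar u|_{[0,R]})+O(R).
\end{align*}
Applying (F1) to the rescaled frame and scaling back, we get
\[
d(p,\gamma(R)+\zeta)\le\ell+CR^{1+1/s}.
\]

Finally we correct the error $\zeta$. Choose, independently of $R$, a basis of $S$ of the form $(d\phi_{t_i})^{-1}X_{J_i}(\gamma(t_i))$ with $t_i>0$ and $|J_i|\le s-1$. Assume $R<\min t_i$, and let $\tau_i=O(R^s)$ be the coordinates of $\zeta$ in this basis. Starting from $\gamma(R)+\zeta$, follow $u|_{[R,T]}$, and at each time $t_i$ insert the control of (F2) for $J_i$ and $-\tau_i$. The added length is $O(R^{s/(s-1)})$. The differential at $\gamma(R)$ of the flow from time $R$ to time $T$ is $d\phi_T+O(R)$. So the first-order displacements cancel up to $O(R^{s+1})$, and the remainders are $O(R^{s+1})$ as well. By (F1), we reach $\gamma(T)$ with additional length $O(R^{1+1/s})$. The minimality of $\gamma$ gives
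\[
T\le\ell+(T-R)+CR^{1+1/s},
\]
which proves the claim.

By Lemma~\ref{lem:direction}, the means $\frac1t\int_0^tu$ converge to a unit vector $v_0$. Hence $\gamma$ has right derivative $X_{v_0}(p)$ at $0$. If $0$ is an interior time, reversing time shows that $\gamma$ also has a left derivative of norm one. By \cite[Theorem 1.1]{HL}, the one-sided derivatives of a length minimizer cannot be linearly independent. So they are equal or opposite.

If they were opposite, the rescaled controls of both curves $t\mapsto\gamma(\pm t)$ would converge to $v_0$ in $L^2$, because they have norm one and their means converge to $v_0$. Then the points $\delta_{1/t}\gamma(\pm t)$ would have a common limit, and (F1) would give $d(\gamma(-t),\gamma(t))=o(t)$. This distance is $2t$, so the derivatives are equal.
\end{proof}

\subsection{The four-dimensional example}
\begin{proof}[Proof of Theorem~\ref{thm:example}]
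Let $\Sigma\subset(0,1)$ be non-empty, compact, and nowhere dense. Choose disjoint intervals $[a_k-7\rho_k,a_k+7\rho_k]\subset(0,1)\setminus\Sigma$, $k\ge1$, whose centers accumulate exactly at $\Sigma$. In particular $\sum\rho_k\le1$. For each $k$, choose $c_k>0$ and smooth non-negative functions $\nu_k,\varphi_k$ of $x$, with $C^k$ norms at most $2^{-k}$, such that
\begin{itemize}
\item $\nu_k$ is supported in $\{\rho_k<|x-a_k|<7\rho_k\}$ and equals $c_k$ on $\{2\rho_k\le|x-a_k|\le6\rho_k\}$,
\item $\varphi_k$ is supported in $\{3\rho_k\le|x-a_k|\le6\rho_k\}$ and equals $c_k$ on $\{4\rho_k\le|x-a_k|\le5\rho_k\}$.
\end{itemize}
Put $b_k=c_k^6\rho_k$, and let $\eps_0>0$ be a small absolute constant. Apply Lemma~\ref{lem:block}, translated to the center $a_k$, with
\[
\eps_k\le\eps_0\,\rho_k\,b_k^{100}
\]
so small that the coefficients in (a) have $C^k$ norms at most $2^{-k}$.

Define $N$, $G$, $P$ by that lemma when $x$ is in the $k$-th interval, and by $N=1$, $G=y^2$, $P=P_0$ elsewhere. These functions are smooth, and so are $\nu=\sum\nu_k$ and $\varphi=\sum\varphi_k$. On $\R^4$ put
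\begin{gather*}
F=\varphi^6(y^6+z^2)+P^{28},\\
X=\partial_x+G\,\partial_z+F\,\partial_w,\qquad Y=\partial_y,
\end{gather*}
and declare $X/N$ and $Y/N$ orthonormal. The length of a horizontal curve is then $L=\int N\,ds$. As polynomials in $y$, the functions $G$ and $F$ have degrees $2$ and $168$, with constant leading coefficients. Therefore $X$, $Y$, $\operatorname{ad}_Y^2X$, and $\operatorname{ad}_Y^{168}X$ are everywhere independent, and the structure is bracket generating.

Let $\gamma$ go from $(0,0,0,0)$ to $(1,0,0,0)$, following the curve of Lemma~\ref{lem:block} over each interval and the $x$-axis elsewhere. It is horizontal with $w=0$, since $F=0$ on it. Moreover
\begin{equation}\label{eq:lengthgamma}
L(\gamma)\le\int_0^1(1+\nu)\,dx+3\eps_0\le3.
\end{equation}
In its arc-length parametrization, $\gamma$ is smooth where $x\notin\Sigma$. Over each interval, $\dot x$ takes both values $1$ and $-1$. Hence the velocity is discontinuous exactly at the times when $x\in\Sigma$. This is a single time if $\Sigma$ is a point. Since $x$ is $1$-Lipschitz, it is a set of positive measure if $\Sigma$ has positive measure. It remains to show that $\gamma$ minimizes length.

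Let $\sigma$ be a horizontal curve with the same endpoints and $L(\sigma)\le L(\gamma)$, parametrized by planar arc length. It stays in a fixed bounded set. All constants below are absolute, and in particular independent of $\eps_0$. We have
\begin{equation}\label{eq:forward}
N\,ds\ge(1+\nu)\,dx+(ds-dx),
\end{equation}
so \eqref{eq:lengthgamma} gives $\int_\sigma(ds-dx)\le3\eps_0$. The endpoint condition on $w$ says that $\int_\sigma F\,dx=0$. Thus
\begin{equation}\label{eq:Phi}
\Phi:=\int_\sigma F\,ds=\int_\sigma F\,(ds-dx)\le C\eps_0.
\end{equation}

Where $\varphi>0$ we have $\dot z=y^2\dot x$, so the derivative of $y^6+z^2$ along $\sigma$ is at most $8(y^6+z^2)^{5/6}$ in absolute value. It follows that $F^{1/6}$ is $C$-Lipschitz along $\sigma$. Hence $F$ is comparable to its maximum on an arc of length at least $(\max_\sigma F)^{1/6}/C$, and
\begin{equation}\label{eq:peak}
\max_\sigma F\le C\Phi^{6/7}.
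\end{equation}

Let $\Lambda\ge\Phi$ be a small positive number. Call an index $k$ \emph{large} if $b_k\ge\Lambda^{1/100}$. Since $\sum b_k\le1$, there are at most $\Lambda^{-1/100}$ large indices. The sum of $\eps_k$ over the other indices is at most $\Lambda$.

Let $k$ be large. By the area formula,
\[
\int_{4\rho_k}^{5\rho_k}\ \sum_{t:\,|x(t)-a_k|=\xi}F(\sigma(t))\,d\xi\le\Phi\le\Lambda.
\]
So there is $\xi_k\in[4\rho_k,5\rho_k]$ such that, at every point of $\sigma$ with $|x-a_k|=\xi_k$,
\[
y^6+z^2\le\Lambda/b_k\le\mu_0^6,\qquad\text{where }\mu_0=\Lambda^{99/600}.
\]
Let $\sigma_k$ be the arc of $\sigma$ that ends at the first time with $x=a_k+\xi_k$ and starts at the last previous time with $x=a_k-\xi_k$. These finitely many arcs are disjoint and are traversed from left to right. Lemma~\ref{lem:block}(c) applies to each of them with the parameter $\mu_0$. Let $D_k$ be the corresponding difference of lengths, so that $D_k+C\mu_0\ge0$.

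Let $\sigma_0$ be the rest of $\sigma$. The exact form $(1+\nu)\,dx$ has the same integral over $\sigma_0$ as over the corresponding part of $\gamma$. By \eqref{eq:forward} and Lemma~\ref{lem:block}(b),
\[
0\ge L(\sigma)-L(\gamma)\ge\sum_{k\text{ large}}D_k+\int_{\sigma_0}(ds-dx)-3\Lambda.
\]
With $\mu=\mu_0\Lambda^{-1/100}=\Lambda^{93/600}$, we deduce that
\begin{equation}\label{eq:almost}
L(\sigma)\ge L(\gamma)-C\mu
\end{equation}
and that, for another absolute constant $C'$,
\begin{equation}\label{eq:budget}
\int_{\sigma_0}(ds-dx)+\sum_{k\text{ large}}(D_k+C\mu_0)\le C'\mu.
\end{equation}

We now estimate the second integral in \eqref{eq:Phi}. Let $\sigma'$ consist of $\sigma_0$ and of the parts of the arcs $\sigma_k$ on which $\varphi>0$. On those parts $|x-a_k|\ge3\rho_k$ and $\nu=c_k\ge\Lambda^{1/600}$. So \eqref{eq:budget} and the first claim of Lemma~\ref{lem:block}(c) give
\[
\int_{\sigma'}(ds-dx)\le C\mu\Lambda^{-1/600}=C\Lambda^{92/600}.
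\]
By \eqref{eq:budget}, the second claim of (c) applies to each $\sigma_k$ with the parameter $C'\mu$. Thus $F=P^{28}\le C\mu^7$ outside $\sigma'$. Together with \eqref{eq:peak}, this yields
\[
\Phi\le C\Lambda^{6/7+92/600}+C\Lambda^{651/600}\le C\Lambda^{101/100}.
\]
If $\Phi>0$, we may take $\Lambda=\Phi$. This contradicts \eqref{eq:Phi} when $\eps_0$ is small enough. Hence $\Phi=0$. We may therefore let $\Lambda\to0$ in \eqref{eq:almost}, and conclude that $L(\sigma)\ge L(\gamma)$.
\end{proof}

\subsection{The classification by rank and dimension}
\begin{proof}[Proof of Corollary~\ref{cor:class}]
Suppose that $n-r\ge2$. To the example above, add coordinates $w_1,\dots,w_{n-r-2}$ with $dw_i=y^{168+i}dx$. The structure remains bracket generating, since the degrees in $y$ are distinct. The projection to $\R^4$ preserves the lengths of horizontal curves, so $\gamma$ lifts to a geodesic. Taking the product with Euclidean $\R^{r-2}$, we obtain a geodesic that is not $C^1$ in rank $r$ and dimension $n$.

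Corank zero is the Riemannian case, so let $n-r=1$. The question is local. We take coordinates $(x,w)\in\R^r\times\R$ and a frame $X_i=\partial_{x_i}+f_i\,\partial_w$, not necessarily orthonormal. The control of a curve is then $\dot x$, and all brackets of length at least $2$ are multiples of $\partial_w$.

Let $\gamma$ be a geodesic in this chart. By (F5) we may assume that it has an abnormal covector $\lambda$, and necessarily $\lambda(\partial_w)\ne0$. Let $s\ge2$ be the least step at a point of $\gamma$. The fields $X_J$ with $2\le|J|<s$ vanish on $\gamma$. Differentiating $\lambda(X_J)=0$ gives
\begin{equation}\label{eq:kernel}
[X_{\dot x(t)},X_J](\gamma(t))=0\qquad\text{for $|J|=s-1$ and almost every $t$}.
\end{equation}

Let $I=[a,b]$ be an interval of small length $\eps$, let $v$ be the mean of $\dot x$ on $I$, and put $q=\gamma(b)$. Apply (F3) to the control that runs backward along $\gamma|_I$ and then equals $v$ for time $\eps$. We have $Z_j(q)=0$ for $j<s$, and $Z_s(q)=O(\eps^{s+1})$ by \eqref{eq:kernel}. So the constant control $v$ on $I$ steers $\gamma(a)$ to $q+O(\eps^{s+1})$.

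By upper semicontinuity, we can fix two times $t_1<t_2$ at which the step is $s$. For small $\eps$, after reversing time if necessary, we may assume that $b\le t_2$. Continue with the control $\dot x$ until time $t_2$, and then join $\gamma(t_2)$ using (F1). Let $\|\cdot\|$ be the norm induced on controls by the inner product at $q$. Minimality gives
\[
\eps\le\eps\|v\|+C\eps^{1+1/s}.
\]
Since $\|\dot x\|=1+O(\eps)$ on $I$, we conclude that
\[
\frac1\eps\int_I\|\dot x-v\|^2=\frac1\eps\int_I\|\dot x\|^2-\|v\|^2\le C\eps^{1/s},
\]
with $C$ independent of $I$. By Campanato's criterion, $\dot x$ has a H\"older continuous representative. Hence $\gamma$ is of class $C^1$.
\end{proof}

\end{document}
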